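\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem*{theoremA}{Theorem}
\newtheorem*{corollaryA}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\uA}{\underline{\mathcal{A}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\E}{\mathsf{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\DS}{DS}
\DeclareMathOperator{\KL}{KL}
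\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\sVect}{sVect}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\triv}{triv}

\title[Duflo--Serganova functors and vacua of derived TQFTs]{Duflo--Serganova functors for modular categories, and the vacua of derived TQFTs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any finite ribbon tensor category $\A$ in characteristic $0$, we prove that every homological residue field of the stable category is again a finite ribbon tensor category. This equips $\A$ with a complete family of Duflo--Serganova functors. These are braided monoidal, homological functors to finite tensor categories, and they detect projectivity, tensor nilpotence, and all prime tensor ideals.

When $\A$ is modular, we show that each target is a super-modular category of smaller Frobenius--Perron dimension, and we compute the corresponding fiber of the derived $3$-dimensional TQFT of $\A$. Up to a filtration, it is the abelian Kerler--Lyubashenko theory of the target, tensored with a positive number of symplectic fermion theories. This is a general mathematical form of the Higgs mechanism for twisted $\mathcal{N}=4$ theories. No finiteness assumption on cohomology is used.
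\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the local geometry of the derived $3$-dimensional field theory which Negron \cite{negron} attaches to a finite modular tensor category $\A$. The cohomology of its state spaces is
\[
\Ext^{\ast}_{\A}(\one,C^{\ot g}\ot X),
\]
where $C\cong C^{\ast}$ is the canonical coend. The degree $0$ part is the abelian theory of Kerler--Lyubashenko and De Renzi et al.\ \cite{kl,dggpr}. Taken together, all degrees form a module over the sphere algebra $\Ext^{\ast}_{\A}(\one,\one)$, and so spread out over a cone. We ask what the theory looks like at a point of this cone other than the vertex.

The answer is that it looks like another abelian theory. Each point determines a new and smaller finite tensor category, modular up to super vector spaces. The fiber of the derived theory is built from the TQFT of that category and a free factor. The main work is to construct the new category, for which no formula is available in general.

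\subsection{Monoidal functors at points of a support variety}

For a Lie superalgebra, an odd element $x$ with $[x,x]=0$ defines the Duflo--Serganova functor $X\mapsto \ker x/\operatorname{im}x$ \cite{ds}. It is monoidal, it kills projectives, and it turns short exact sequences into long ones. Related functors in positive characteristic are the $\pi$-points of Friedlander--Pevtsova \cite{fp} and the semisimplifying functors of \cite{bfrsw}. All of these restrict to a small subalgebra. An abstract tensor category comes with no such subalgebras.

Balmer, Krause, and Stevenson \cite{bks,balmer} provide a formal substitute, the \emph{homological residue fields} of a tensor triangulated category. (See \cite{nvy} for the non-symmetric setting.) These are abelian monoidal categories produced by Zorn's lemma. Nothing in the construction makes them rigid or of finite length, and their unit can fail to be simple.

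More is known for symmetric categories. O'Sullivan \cite{osullivan} and Hyslop \cite{hyslop} construct abelian hulls and residue fields for Schur-finite categories in characteristic $0$. Sherman \cite{sherman} relates semi-exact functors out of finite symmetric tensor categories to the Balmer spectrum. On the braided side, the closest work we know concerns tilting modules for quantum groups. There Coulembier, Etingof, and Ostrik \cite{ceo} attach tensor categories to nilpotent orbits, and Ostrik and Utiralova \cite{ou} find an exotic modular category among them. We prove that a phenomenon of this kind occurs for every finite ribbon category, with no Lie theory in the background.

\subsection{Vacua of twisted QFTs}

Derived TQFTs are meant to model topological twists of $3$-dimensional $\mathcal{N}=4$ theories \cite{cdgg,negron}. In that setting the spectrum of the sphere algebra is a moduli space of vacua \cite{ccg}. On moving to a nonzero vacuum, one expects a smaller interacting theory together with some decoupled free hypermultiplets. The twist of a free hypermultiplet is the theory of symplectic fermions. Our results establish this picture for all finite modular categories, and we borrow the word \emph{vacuum} for a point of the homological spectrum (Definition \ref{def:vacuum}).

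\subsection{Duflo--Serganova functors for ribbon categories}

We work over an algebraically closed field $k$ of characteristic $0$.

\begin{theoremA}[\ref{thm:residue}, \ref{thm:ds}]
Let $\A$ be a finite ribbon tensor category. For each vacuum $\p$, the homological residue field of the stable category at $\p$ is a finite ribbon tensor category over an extension of $k$.

Consequently there is a finite braided tensor category $\A_{\p}$, whose M\"uger center is $\sVect$, and a braided monoidal functor
\[
\DS_{\p}:\A\to\A_{\p}
\]
which kills projectives and sends short exact sequences to $6$-periodic exact sequences. These functors jointly detect projectivity and tensor nilpotence. Their kernels are exactly the prime thick ideals of the stable category.
\end{theoremA}

The proof begins from the braid group actions on the tensor powers of an object. Exponential growth restricts the Specht modules which occur there, as in Deligne's work \cite{deligne}. From this restriction we build a dimension function on the residue category, and show that any nonzero proper subobject of the unit has dimension exactly $1/2$. This leads to finite length and rigidity. A trace computation then shows that such a subobject could exist only if $3=0$.

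\subsection{Phenomena in the field theory}

Let $\Cob$ be the category of connected surfaces with one boundary circle and connected anomalous bordisms. The Kerler--Lyubashenko functor $\KL_{\A}:\Cob\to\A$ sends the genus $g$ surface to $C^{\ot g}$. Negron's theory, on such bordisms, is obtained from it by applying derived Homs. The fiber at $\p$ is obtained by applying $\DS_{\p}$ instead. We write $\KL_{\E}$ for the symplectic fermion theory, whose state spaces are the exterior algebras $\wedge^{\ast}H_1(\Sigma)$.

\begin{theoremA}[\ref{thm:fiber}]
Let $\A$ be a finite modular tensor category and $\p$ a vacuum. Then $\A_{\p}$ is super-modular. There is an integer $n\geq 1$, and a filtration of $\DS_{\p}\circ\KL_{\A}$ by subfunctors, for which
\[
\gr\big(\DS_{\p}\circ\KL_{\A}\big)\ \cong\ \KL_{\A_{\p}}\ot\KL_{\E}^{\ot n}.
\]
Furthermore $\frac{1}{2}\FP(\A_{\p})\leq 4^{-n}\FP(\A)$.
\end{theoremA}

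\begin{corollaryA}[\ref{cor:states}]
Modulo tensor nilpotent classes, the positive degree parts of the derived state spaces of $\A$ embed into the product of their fibers over all vacua. The embedding commutes with all bordisms in $\Cob$, and in particular with mapping class groups.
\end{corollaryA}

\begin{remark}
We do not prove that the filtration splits. We neither use nor prove finite generation of cohomology, and we do not identify the vacua with the homogeneous primes of $\Ext^{\ast}_{\A}(\one,\one)$. The conjectures of \cite{negron} on extended theories and local systems are not addressed here.
\end{remark}

\subsection{Outline}

\begin{itemize}
\item {\bf Background.} Section \ref{sect:residue} collects the formal properties of residue categories.
\item {\bf Braids and dimensions.} Section \ref{sect:braids} proves a uniform bound for tensor powers of a nilpotent morphism. Section \ref{sect:dim} constructs the dimension function and applies the bound.
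\item {\bf The functors.} The first theorem is proved in Section \ref{sect:ds}.
\item {\bf Field theory.} We analyze the coend at a vacuum in Section \ref{sect:coend}, and compute the fibers of the TQFT in Section \ref{sect:fibers}. Section \ref{sect:questions} records two questions.
\end{itemize}

\section{Residue categories}
\label{sect:residue}

We fix conventions and recall the construction of \cite{bks}. That construction is stated for symmetric categories, but the properties listed here use only a braiding.

\subsection{Tensor categories}

Finite tensor categories are as in \cite{egno}, so all objects have finite length. An object of a braided category is \emph{transparent} if its double braiding with every object is trivial. The transparent objects form the M\"uger center. A finite ribbon category is \emph{modular} if this center is trivial, and \emph{super-modular} if it is $\sVect$ with trivial twist.

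Throughout, $\A$ is a non-semisimple finite ribbon category over $k$, and $G$ is the direct sum of its simple objects. The stable category $\uA$ is a Krull--Schmidt, rigid, braided triangulated category. Each of its triangles is isomorphic to one coming from a short exact sequence in $\A$.

\subsection{Vacua}

Let $\M$ be the abelian category of finitely presented additive functors $\uA^{op}\to\mathrm{Ab}$, and let $h:\uA\to\M$ be the Yoneda functor. The product on $\uA$ extends to a right exact braided product on $\M$. A \emph{Serre ideal} is a Serre subcategory which is stable under each $hX\ot-$.

\begin{definition}\label{def:vacuum}
A vacuum for $\A$ is a maximal proper Serre ideal $\p\subset\M$. The residue category, or homological residue field, at $\p$ is the quotient $\R=\M/\p$. We write $F:\A\to\uA\to\R$ for the induced functor.
\end{definition}

The following properties are immediate from the construction.
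\begin{enumerate}
\item[(R1)] $\R$ is braided monoidal with right exact product, and $F$ is braided monoidal. Each $FX$ is dualizable, and hence flat.
\item[(R2)] $F$ sends triangles to long exact sequences. We have $F(X[1])=\Pi\ot FX$, where $\Pi=F(\one[1])$ is invertible and transparent, with self-braiding $-1$.
\item[(R3)] Every object is the cokernel of some $Fg$, and embeds in some $FX$. Every subobject of $FY$ is the image of some $Fg$. In particular, every object has a finite filtration by subquotients of $FG$.
\item[(R4)] The only Serre ideals in $\R$ are $0$ and $\R$. So, given $M\neq 0$, every object has a finite filtration by subquotients of some $M\ot FY$.
\item[(R5)] A natural transformation $X\to X\ot Y$ on $\A$, with $Y$ fixed, extends uniquely to a natural transformation $M\to M\ot FY$ on $\R$.
\end{enumerate}
We fix a vacuum $\p$. A morphism $f$ is called \emph{nilpotent} if $f^{\ot a}=0$ for some $a$.

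\begin{lemma}[cf.\ \cite{bks,balmer}]\label{lem:nil}
Consider maps $f:X\to\one$ and $\eta:\one\to Y$ in $\A$. If $Ff$ is not epic then it is nilpotent. If $F\eta$ is not monic then it is nilpotent.
\end{lemma}

\begin{proof}
By flatness of $FX$, the objects $M$ for which $(Ff)^{\ot a}\ot M=0$ at some $a$ form a Serre ideal. It contains the cokernel of $Ff$. So it contains $\one$, by (R4). For $\eta$, the analogous ideal contains the kernel of $F\eta$.
\end{proof}

\section{Braids acting on tensor powers}
\label{sect:braids}

An inclusion $\one\to Y$ filters each power $Y^{\ot n}$ by the number of unit factors. We show that, when the inclusion is nilpotent in $\R$, a bounded number of layers already detects all of $F(Y^{\ot n})$. Characteristic $0$ is essential here.

\subsection{Constituents}

Suppose a group acts on an object $M$, in a $k$-linear abelian category, through a finite-dimensional quotient of its group algebra. The powers of the radical give $M$ a finite invariant filtration whose factors are sums of objects $V\ot_kN$, with $V$ a simple module and $N\neq 0$. We call these $V$ the \emph{constituents} of $M$. Equivalently, $e_VM\neq 0$ for a primitive idempotent $e_V$ belonging to $V$. The constituents of an extension are those of its two terms.

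We apply this to the braid group $B_n$, acting on $X^{\ot n}$ and on $F(X^{\ot n})$. Each constituent of the latter is a constituent of the former. The Specht module $S^{\lambda}$ is viewed as a $B_{|\lambda|}$-module.

\begin{lemma}\label{lem:hook}
For $X$ in $\A$ we have $\dim\End(X^{\ot n})\leq\FP(X)^{2n}$. There is an integer $s$ such that $\lambda_s<s$ whenever $S^{\lambda}$ is a constituent of $X^{\ot|\lambda|}$.
\end{lemma}

\begin{proof}
The first claim holds because length is bounded by $\FP$. If $\lambda_s\geq s$ then, by restriction, the Specht module of the $s\times s$ square is a constituent of $X^{\ot s^2}$. So its dimension is at most $\FP(X)^{s^2}$. By the hook formula this dimension is at least $(s^2)!/(2s)^{s^2}\geq (s/2e)^{s^2}$. This is impossible for large $s$.
\end{proof}

\subsection{Idle strands}

A finite-dimensional simple $B_n$-module $V$ is semisimple over the pure braid group $P_n$, with conjugate simple summands. Say that strand $i$ is \emph{idle} in such a summand if the kernel of the map $P_n\to P_{n-1}$ which forgets strand $i$ acts trivially. Say that $V$ has an idle strand if its summands do.

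The braids in $B_{m+j}$ which preserve the set of the last $j$ strands form a subgroup $B_{m,j}$, and it surjects onto $B_m\times S_j$. For an object $M$ with a $B_m$-action, and an $S_j$-module $U$, we write $M\circ U$ for the object induced from $M\boxtimes U$ along $B_{m,j}\subset B_{m+j}$. Its constituents are the composition factors of the modules $V'\circ U$, where $V'$ runs over the constituents of $M$.

\begin{lemma}\label{lem:idle}
\begin{enumerate}
\item For any simple $B_n$-module $V$, the restriction to some $B_m\times B_{n-m}$ contains a module $V'\boxtimes S^{\lambda}$ in which $V'$ is simple and has no idle strand.
\item Let $V'$ be simple and $j\geq 1$. Each composition factor of $V'\circ U$ has an idle strand. If one of them is a Specht module, then so is $V'$, and $V'\circ U$ is the usual induction product for symmetric groups.
\end{enumerate}
\end{lemma}

\begin{proof}
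(1) For some $m$ there are simple $P_n$-summands whose idle strands are exactly $m+1,\dots,n$. Their sum is stable under $B_{m,n-m}$, which acts on it through $B_m\times S_{n-m}$. Take a simple submodule. (2) Over $P_n$, the module $V'\circ U$ is a sum of conjugates of the pullback of $V'$ along $P_n\to P_m$. Both claims follow.
\end{proof}

\subsection{A uniform bound}

Consider an exact sequence $0\to\one\overset{\eta}\to Y\to Z\to 0$ in $\A$. Let $Y^n_j\subseteq Y^{\ot n}$ be the sum of the subobjects obtained by replacing $j$ of the factors with $\one$. This filtration is $B_n$-stable, and
\begin{equation}\label{eq:gr}
Y^n_j/Y^n_{j+1}\ \cong\ Z^{\ot(n-j)}\circ\triv_j.
\end{equation}

\begin{proposition}\label{prop:uniform}
If $F\eta$ is nilpotent, then there is an integer $t$ for which the map $F(Y^{\ot n})\to F(Y^{\ot n}/Y^n_t)$ is monic for all $n$.
\end{proposition}

\begin{proof}
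Take $a\geq 2$ with $(F\eta)^{\ot a}=0$. Let $N_m$ be the kernel of
\[
q_m:F(Y^{\ot m})\to F(Y^{\ot m}/Y^m_a).
\]
It is the image of $F(Y^m_a)$. Call a simple $B_m$-module \emph{good} if it is not a constituent of $N_m$.

{\it I.\ Modules with no idle strand, the sign module, and the trivial module are good.} The first two are not even constituents of $Y^m_a$. This follows from \eqref{eq:gr}, Lemma \ref{lem:idle}(2), and the Pieri rule.

For the trivial module we may assume $m\geq a$. Consider the equivariant surjection
\[
\pi:Y^{\ot(m-a)}\circ\triv_a\to Y^m_a
\]
induced by $id\ot\eta^{\ot a}$. Filter both sides by the total number $j\geq a$ of unit factors. In degree $j$ we obtain the map
\[
Z^{\ot(m-j)}\circ U_j\to Z^{\ot(m-j)}\circ\triv_j,
\]
where $U_j$ is the permutation module on the $a$-element subsets of $\{1,\dots,j\}$. In characteristic $0$ the kernel of $U_j\to\triv_j$ has no trivial composition factor. So, by Lemma \ref{lem:idle}(2), the trivial module is not a constituent of $\ker\pi$. Hence $\pi$ is an isomorphism on the summands cut out by $e_{\triv}$. But $F$ kills the composite of $\pi$ with the inclusion into $Y^{\ot m}$, since $(F\eta)^{\ot a}=0$. Therefore $e_{\triv}N_m=0$.

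{\it II.\ The general case.} Take $s$ as in Lemma \ref{lem:hook} for $Y$, and put $t=(2s+1)a$. Let $N$ be the kernel of the map in the statement, and suppose it has a constituent $V$. Choose $V'\boxtimes S^{\lambda}$ as in Lemma \ref{lem:idle}(1). Then $S^{\lambda}$ is a constituent of $Y^{\ot|\lambda|}$, so $\lambda$ is a union of at most $s$ rows and $s$ columns. By the Littlewood--Richardson rule, the restriction of $S^{\lambda}$ to some Young subgroup with at most $2s$ factors contains a product of trivial and sign modules. So there is a decomposition $n=n_1+\dots+n_r$, with $r\leq 2s+1$, for which $N$ has a $\prod_iB_{n_i}$-constituent $V_1\boxtimes\dots\boxtimes V_r$ with every $V_i$ good.

Among any $t$ tensor factors, at least $a$ lie in a single block of this decomposition. Hence $N\subseteq\ker(q_{n_1}\ot\dots\ot q_{n_r})$. Apply the maps $q_{n_i}$ one at a time. By flatness, this kernel is filtered by subobjects of tensor products in which some $i$-th factor is $N_{n_i}$. So each of its constituents has a factor $V_i$ which is not good. This is a contradiction, and thus $N=0$.
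\end{proof}

\section{Dimensions in a residue category}
\label{sect:dim}

At this stage we do not know that $\R$ has any simple objects. We construct a real-valued substitute for length, and use it to measure subobjects of the unit.

\subsection{Counting long rows}

For $X$ in $\uA$, consider the partitions $\lambda$ for which $S^{\lambda}$ is a constituent of $F(X\oplus X[1])^{\ot|\lambda|}$. Let $\row(X)$ be the number of indices $i$ for which $\lambda_i$ is unbounded on this set. It is finite by Lemma \ref{lem:hook}.

\begin{lemma}\label{lem:row}
For all objects $U$ and $X$, and all triangles $X\overset{g}\to Y\to Z$, the following hold.
\begin{enumerate}
\item $\row(U\oplus X[1])=\row(U\oplus X)$.
\item $\row(U\oplus Z)\leq\row(U\oplus X\oplus Y)$, with equality if $Fg=0$.
\item $\row(U\oplus\one)>\row(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the definition of $\row$, the shift replaces a summand $FX$ with $\Pi^{2}\ot FX$. The invertible object $\Pi^{2}$ is transparent with trivial self-braiding. So the part of a tensor power which has degree $j$ in this summand is tensored with $\Pi^{2j}$, and its constituents do not change.

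(2) Represent the triangle by an exact sequence $0\to Y\to Z\to X[1]\to 0$. Add $U$ to the first two terms, then add the shift of the whole sequence. We obtain an exact sequence $0\to T'\to T\to T''\to 0$. The power $T^{\ot n}$ has an invariant filtration with associated graded object $(T'\oplus T'')^{\ot n}$. Since $F$ is homological, each constituent of $F(T)^{\ot n}$ is one of $F(T'\oplus T'')^{\ot n}$. If $Fg=0$ then $0\to FT'\to FT\to FT''\to 0$ is an exact sequence of flat objects, so the two sets of constituents agree. Now apply (1).

(3) By the Pieri rule, we may add any horizontal strip to a partition for $U$ and obtain a partition for $U\oplus\one$. In particular we may make row $i+1$ as long as the old row $i$, and the first row as long as we like.
\end{proof}

\subsection{The dimension function}

A rank function on a triangulated category is a shift-invariant function $r$ on objects, with values in $\mathbb{R}_{\geq 0}$, which is additive on sums and subadditive on triangles \cite{cl}. We use the theorem of Conde, Gorsky, Marks, and Zvonareva \cite{cgmz} that the formula
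\[
d(\operatorname{im}hg)=\tfrac{1}{2}\big(r(X)+r(Y)-r(Z)\big),\quad\text{for a triangle }X\overset{g}\to Y\to Z,
\]
then defines a non-negative function on $\M$ which is additive on exact sequences.

\begin{proposition}\label{prop:d}
There is an additive function $d:\R\to\mathbb{R}_{\geq 0}$ which vanishes only at $0$, and which satisfies $d(\one)=d(\Pi)=1$ and $d(FX\ot M)=d(FX)d(M)$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the $\mathbb{Q}$-vector space with a basis given by the shift orbits of indecomposables in $\uA$. For a triangle as above, put $\chi(g)=[X]+[Y]-[Z]$. Let $\Gamma^+$ be the convex cone spanned by all $\chi(g)$, and by $-\chi(g)$ whenever $Fg=0$. It contains each $[X]$. It also contains $\ell[G]-[X]$ when $X$ has length $\ell$. So $[G]$ is an order unit.

We claim that $-[G]\notin\Gamma^+$. Otherwise $-[\one]\in\Gamma^+$, since $\one$ is a summand of $G$. After clearing denominators and summing triangles, we have $m[\one]+\chi(g)=\chi(g')$ with $m>0$ and $Fg'=0$. This says that $\one^{\oplus m}\oplus X\oplus Y\oplus Z'$ and $X'\oplus Y'\oplus Z$ agree up to shifts of summands. For $U=X\oplus Y\oplus X'\oplus Y'$, parts (1) and (2) of Lemma \ref{lem:row} give
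\[
\row(U\oplus\one^{\oplus m})=\row(X'\oplus Y'\oplus Z)\leq\row(U).
\]
This contradicts part (3).

By Hahn--Banach there is now a linear functional on $\Gamma$ which is non-negative on $\Gamma^+$ and equals $1$ at $[G]$. It is a rank function, and its additive function vanishes on $\p$. So the set $\mathsf{D}$ of shift-invariant additive functions $d:\R\to\mathbb{R}_{\geq 0}$ with $d(FG)=1$ is nonempty. It is convex, and by (R3) it is compact for pointwise convergence.

Put $(T_Xd)(M)=d(FX\ot M)$. The operators $T_X$ commute, because of the braiding. Rescaling $d+T_Xd$ defines a continuous self-map of $\mathsf{D}$. Let $\mathsf{D}_0$ be a minimal nonempty closed convex subset which is stable under all of these maps. For each $X$, the Schauder--Tychonoff theorem provides an eigenvector for $T_X$ in $\mathsf{D}_0$. The eigenvectors in $\mathsf{D}_0$ with this eigenvalue form a closed, convex, stable subset, which must be all of $\mathsf{D}_0$. So any $d\in\mathsf{D}_0$ is a common eigenvector. The objects on which it vanishes form a proper Serre ideal, which is $0$ by (R4). Rescale so that $d(\one)=1$.
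\end{proof}

\subsection{Subobjects of the unit}

\begin{lemma}\label{lem:half}
If $I$ is a subobject of $\one$ in $\R$, other than $0$ and $\one$, then $d(I)=1/2$.
\end{lemma}

\begin{proof}
Write $I$ as the image of $Ff$, with $f:X\to\one$ epic in $\A$. Complete $f$ to a triangle $X\to\one\overset{\eta}\to Y$ with $\eta$ monic in $\A$. The cokernel $Z$ of $\eta$ is stably $X[1]$, and the kernel of $f$ is stably $Y[-1]$. We have an exact sequence
\begin{equation}\label{eq:five}
0\to I\to\one\to FY\to FZ\to\Pi\ot I\to 0.
\end{equation}
So $d(FY)-d(FX)=1-2d(I)$. Both $F\eta$ and $Ff$ are nilpotent, by Lemma \ref{lem:nil}.

Proposition \ref{prop:uniform} and \eqref{eq:gr} give
\[
d(FY)^n\leq\sum_{j<t}\binom{n}{j}d(FZ)^{n-j}
\]
for all $n$, with $t$ fixed. Thus $d(FY)\leq d(FZ)=d(FX)$.

Next apply the proposition to $f^{\ast}:\one\to X^{\ast}$. It says that $F$ kills the inclusion $(X^{\ast})^n_t\to(X^{\ast})^{\ot n}$, for a new constant $t$. So $F$ kills the dual map as well. Hence $F(X^{\ot n})$ is a quotient of $F(T_n)$, where $T_n$ is dual to $(X^{\ast})^{\ot n}/(X^{\ast})^n_t$. The object $T_n$ is filtered by $\binom{n}{j}$ copies of $(\ker f)^{\ot(n-j)}$, for $j<t$. The same estimate now gives $d(FX)\leq d(FY)$.
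\end{proof}

\section{Duflo--Serganova functors}
\label{sect:ds}

By Lemma \ref{lem:half} the unit of $\R$ has length $1$ or $2$. We treat the two cases together until we have enough rigidity to exclude the second.

\subsection{Finite length}

If $\one$ is simple, put $J=\kappa=\one$ and $\R_0=\R$. Otherwise let $J\subset\one$ be a simple subobject, with simple quotient $\kappa$. Write $JM$ for the image of $J\ot M\to M$. By Lemma \ref{lem:nil} and simplicity, $JJ=0$. There is no other nonzero proper subobject $J'$, since then $\one=J\oplus J'$ and $J=JJ+JJ'=0$. In this case let $\R_0$ consist of the objects $M$ with $JM=0$.

In both cases $\R_0$ is closed under subquotients, and is monoidal with unit $\kappa$. Each of its objects is the cokernel of some $\kappa\ot Fg$. Any map from $M\in\R_0$ to $FW$ lands in $J\ot FW$, since the adjoint map $M\ot FW^{\ast}\to\one$ lands in $J$.

\begin{lemma}\label{lem:four}
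Suppose $\one$ is not simple, and take $Y$ and $Z$ as in \eqref{eq:five} for $I=J$. There is an exact sequence
\[
0\to\Pi\ot J\ot J\to\kappa\ot FY\to\kappa\ot FZ\to\Pi\ot J\to 0.
\]
Moreover $J^{\ot n}\neq 0$ for all $n$.
\end{lemma}

\begin{proof}
Let $B=FY/\kappa\subseteq FZ$, so that $FZ/B=\Pi\ot J$. The subobject $\kappa\subseteq FY$ lies in $J\ot FY$, and so $\kappa\ot FY=B/JB$. Since $J$ kills $FZ/B$, we have $J\ot FZ\subseteq B$. Hence the map $B/JB\to\kappa\ot FZ$ has cokernel $FZ/B$ and kernel $(J\ot FZ)/JB=J\ot(FZ/B)$. This is the stated sequence.

We have $d(FY)=d(FZ)$, so $d(J\ot J)=d(J)>0$. The first map in the sequence is therefore nonzero. Its adjoint $\Pi\ot J\ot J\ot FY^{\ast}\to\kappa$ is then epic, and so are all of its tensor powers.
\end{proof}

\begin{proposition}\label{prop:length}
All objects in $\R$ have finite length, and $\R$ has finitely many simple objects.
\end{proposition}

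\begin{proof}
Consider a chain $0=M_0\subsetneq\dots\subsetneq M_L=\kappa\ot FX$. Choose maps
\[
a_i:FU_i\to\kappa\ot FX\quad\text{and}\quad b_i:\kappa\ot FX\to J\ot FW_i
\]
so that $a_i$ has image $M_i$ and $b_i$ has kernel $M_{i-1}$. Then $b_ia_j=0$ for $j<i$, while $b_ia_i$ is adjoint to an epimorphism onto $J$. Since $J^{\ot n}\neq 0$, every tensor product of maps $b_ia_i$ is nonzero.

For a word $w$ of length $n$ in $1,\dots,L$, let $a_w$ and $b_w$ be the corresponding tensor products. Fix $w$. For each rearrangement $w'$, choose a braid $\beta_{w'}$ which takes $w$ to $w'$. By naturality of the braiding, for rearrangements $w'$ and $w''$ we have $b_{w''}\beta_{w'}a_w\neq 0$ if and only if $w'=w''$. So the braids $\beta_{w'}$ act by linearly independent operators on $(\kappa\ot FX)^{\ot n}$, and hence on $X^{\ot n}$. Some word has at least $L^n/(n+1)^L$ rearrangements. Lemma \ref{lem:hook} now gives $L\leq\FP(X)^2$.

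Thus all objects in $\R_0$ have finite length. Every object in $\R$ is an extension of two such objects. By (R3), every simple is a composition factor of $FG$.
\end{proof}

\subsection{Rigidity and finiteness}

The extremal argument in the next proof is in the spirit of Skryabin's projectivity theorems \cite{skryabin}.

\begin{proposition}\label{prop:rigid}
The product on $\R_0$ is exact, $\R_0$ is rigid, and $d/d(\kappa)$ is multiplicative on $\R_0$.
\end{proposition}

\begin{proof}
Fix $M\in\R_0$. By right exactness, $N\mapsto d(M\ot N)$ is subadditive on exact sequences. So the ratio $d(M\ot N)/d(N)$ attains its maximum $\mu$ at one of the finitely many simples, say $N_0$. Call $N$ \emph{extremal} if $d(M\ot N)=\mu\,d(N)$. If $0\to N'\to N\to N''\to 0$ is exact and $N$ is extremal, then
\[
\mu\,d(N)=d(M\ot N)\leq d(M\ot N')+d(M\ot N'')\leq\mu\,d(N).
\]
So $N'$ and $N''$ are extremal, and $M\ot-$ preserves exactness of the sequence.

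Extremal objects are also stable under $-\ot FY$. By (R4), $\kappa$ is a subquotient of some $N_0\ot FY$, so it is extremal. Hence every object in $\R_0$ is extremal, being a quotient of some $\kappa\ot FY$. This proves exactness and multiplicativity. Finally, when the product is exact, the cokernel of a map between dualizable objects is dualizable. Its dual is the kernel of the dual map.
\end{proof}

\begin{theorem}\label{thm:residue}
The unit of $\R$ is simple, and $\R$ is a finite ribbon tensor category over the field $\End_{\R}(\one)$.
\end{theorem}

\begin{proof}
The twist extends to $\R$ by (R5). So $\R_0$ is a ribbon tensor category over $\End(\kappa)$, and $X\mapsto\kappa\ot FX$ preserves categorical dimensions.

Suppose $\one$ is not simple. The multiplicative function $d_0=d/d(\kappa)$ is bounded above and below by multiples of the length. So $d_0(M)$ is the growth rate of the length of $M^{\ot n}$, and it is invariant under duality. By Lemma \ref{lem:half}, $d_0(J)=1$. Hence the evaluation $J^{\ast}\ot J\to\kappa$ is an isomorphism, and $j=\dim J$ satisfies $j^2=1$. On the other hand $\dim Y=1+\dim Z$ and $\dim\one[1]=-1$. Taking dimensions in Lemma \ref{lem:four} gives
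\[
j^2-j+1=0.
\]
So $j=2$, and $3=0$. This is a contradiction. Hence $\one$ is simple and $\R=\R_0$.

It remains to produce enough injectives. The argument adapts the Hopf algebra criterion of \cite{ad}. Let $\ell$ bound the Loewy lengths in $\A$. Each $FX$ has a filtration with at most $\ell$ factors, all of them subquotients of sums of copies of $FG$. So Loewy lengths in $\R$ are bounded. The injective hull $P$ of $\one$ in $\operatorname{Ind}\R$ therefore has finite Loewy length, and admits a nonzero map $\varphi:P\to N$ to a simple object.

Choose a subobject $U\subseteq P$ of finite length with $\varphi|_U\neq 0$. The composite
\[
\one\to U\ot U^{\ast}\to P\ot U^{\ast}\to N\ot U^{\ast}
\]
is nonzero. Since $P\ot U^{\ast}$ is injective, this composite extends to a map $P\to N\ot U^{\ast}$. The extension is nonzero on the socle, and so is monic. Thus $P$ lies in $\R$, and each $M$ embeds in the injective object $P\ot M$.
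\end{proof}

\begin{remark}
The relation $3=0$ does occur. For $\mathbb{Z}/3$ in characteristic $3$, the category $\M$ is its own residue category, and its unit has length $2$. So the theorem fails in positive characteristic.
\end{remark}

\subsection{The functors $\DS_{\p}$}

From now on we extend scalars in $\R$ to an algebraic closure $K$ of $\End(\one)$, and keep the same notation. Let $\R'$ be the M\"uger center. By Deligne's theorem \cite{deligne} it has a super fiber functor, which sends $\Pi$ to the odd line. So there is a simple commutative algebra $O$ in $\R'$ whose modules in $\R'$ form the category $\sVect$.

The algebra $O$ remains simple in $\R$. Simple algebras in finite tensor categories are exact, and modules over a simple commutative algebra form a finite tensor category \cite{csz}. Since $O$ is transparent, this module category is braided. The free module functor $\Phi=O\ot-$ is exact, faithful, and braided monoidal.

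\begin{definition}
We let $\A_{\p}$ be the category of $O$-modules in $\R$, and put $\DS_{\p}=\Phi\circ F$.
\end{definition}

\begin{theorem}\label{thm:ds}
The M\"uger center of $\A_{\p}$ is $\sVect$. The functor $\DS_{\p}$ is braided monoidal and homological on $\uA$, it sends $\one[1]$ to the odd line, and $\FP\DS_{\p}(X)\leq\FP X$. Furthermore:
\begin{enumerate}
\item A morphism in $\uA$ is nilpotent if and only if every $\DS_{\p}$ kills it.
\item An object in $\A$ is projective if and only if every $\DS_{\p}$ kills it.
\item The kernels of the $\DS_{\p}$ are exactly the prime thick ideals in $\uA$.
\end{enumerate}
\end{theorem}

\begin{proof}
An $O$-module which braids trivially with all free modules has its underlying object in $\R'$. This identifies the M\"uger center. Since $\DS_{\p}$ is homological, we have $\FP\DS_{\p}(X)\leq c\FP X$ for a constant $c$. Passing to tensor powers removes the constant.

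For the remaining claims we follow Balmer \cite{balmer}. In a tensor category, products of nonzero morphisms are nonzero. So each $\DS_{\p}$ kills nilpotent morphisms, and its kernel is prime.

(1) By adjunction it suffices to treat a map $f:X\to\one$ which is not nilpotent. The objects of $\M$ which are killed by some power of $hf$ form a proper Serre ideal, and it contains the cokernel of $hf$. At any vacuum containing this ideal, $Ff$ is epic.

(2) Apply (1) to the identity of $X$, and note that $X$ is a summand of $X^{\ot n}\ot(X^{\ast})^{\ot(n-1)}$.

(3) Given a prime $\mathcal{P}$, choose a Serre ideal $\mathcal{S}$ which is maximal subject to $h^{-1}(\mathcal{S})=\mathcal{P}$. Such ideals exist: take the kernel of the functor on $\M$ induced by $\uA\to\uA/\mathcal{P}$. For $Y\notin\mathcal{P}$, the ideal $\{M:hY\ot M\in\mathcal{S}\}$ has the same property, and so equals $\mathcal{S}$. Hence $\mathcal{S}$ contains the cokernel of $h(Y^{\ast}\ot Y)\to h\one$. Any larger Serre ideal contains some such $hY$, and so contains $h\one$. Thus $\mathcal{S}$ is a vacuum, with kernel $\mathcal{P}$.
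\end{proof}

\section{The coend at a vacuum}
\label{sect:coend}

From here on $\A$ is modular. Since $F$ is not exact, it need not take the coend of $\A$ to the coend of $\R$. We show that the discrepancy is an exterior algebra, and explain how to remove one odd generator at a time.

\subsection{Modular Hopf algebras}

\begin{definition}
A modular Hopf algebra, in a braided tensor category, is a Hopf algebra $H$ with a nondegenerate Hopf pairing $\omega$, a two-sided integral $\Lambda:\one\to H$ with $\omega(\Lambda,\Lambda)=1$, and a convolution invertible form $\vartheta:H\to\one$ which satisfies
\begin{equation}\label{eq:ribbon}
\vartheta\circ\mathrm{mult}=\omega\ast(\vartheta\ot\vartheta).
\end{equation}
\end{definition}

The coend $C=\int^XX^{\ast}\ot X$ of $\A$ is a modular Hopf algebra. We use the following standard facts \cite{majid,lyubashenko,kl}.
\begin{enumerate}
\item[(C1)] There is a natural coaction $\rho_X:X\to X\ot C$, compatible with tensor products. The twist is $(id\ot\vartheta)\rho_X$.
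\item[(C2)] The pairing turns $\rho_X$ into a natural action $X\ot C\to X$. The double braiding of $X$ and $Y$ is obtained by coacting on $Y$ and then acting on $X$.
\item[(C3)] For $X=C$, the natural action and coaction are the adjoint ones.
\end{enumerate}
Now $H=F(C)$ is a modular Hopf algebra in $\R$. By (R5) and (R3), statements (C1)--(C3) hold for $H$ and all objects of $\R$. The matrix coefficients of the coactions $\rho_M$ span a Hopf subalgebra $H_0\subseteq H$, which is the image of the coend of $\R$.

\subsection{The exterior part}

\begin{proposition}\label{prop:exterior}
There is a transparent subobject $V\subseteq H$ of central primitive elements, with $\omega(H_0,V)=0$, such that $\Phi(V)$ is a purely odd vector space of some dimension $v\geq 1$ and $\FP H=2^v\FP H_0$.
\end{proposition}

\begin{proof}
By (C3) the adjoint action preserves every subobject of $H$. So $H_0$ is normal, and $Q=H/HH_0^+$ is a Hopf algebra. The natural action and coaction on $Q$ induce its own adjoint action and coaction. Every natural coaction takes values in $H_0$, and $H_0$ maps trivially to $Q$. So $Q$ is transparent, by (C2). For the same reason its adjoint coaction is trivial, which means that $Q$ is cocommutative.

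The regular comodule $C$ is the image of $\int^XX^{\ast}\boxtimes X$ under the exact functor $X\boxtimes Y\mapsto(X\ot Y,id\ot\rho_Y)$. So it has a finite filtration by comodules of this form, with $X$ and $Y$ simple. Applying $F$, we see that the regular comodule $H$ is filtered by $H_0$-comodules. In particular $Q$ is filtered by trivial $Q$-comodules, so it is a connected coalgebra.

Define $H_{(i)}/H_{(i-1)}$ inductively as the largest $H_0$-subcomodule of $H/H_{(i-1)}$. This filtration reaches $H$, and it is stable under right multiplication by $H_0$. Its factors are Hopf modules over $H_0$. By the fundamental theorem of Hopf modules \cite{lyubashenko} they are free, and hence flat. Applying $-\ot_{H_0}\one$ therefore gives $\FP H=\FP Q\cdot\FP H_0$.

Now $\Phi(Q)$ is a finite-dimensional, connected, cocommutative Hopf superalgebra in characteristic $0$. By Milnor--Moore it is an exterior algebra on some number $v$ of odd primitives, and so is its dual. Under $\omega$, the dual of $Q$ is the Hopf subalgebra of $H$ which annihilates $HH_0^+$. Let $V$ be its object of primitives. Then $\omega(H_0,V)=0$, so $V$ acts by zero on every object of $\R$. By (C3), it is central.

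It remains to see that $H_0\neq H$. Let $z$ be the natural endomorphism of $id_{\A}$ given by the action of $\Lambda$. By (C2) the image of each $z_X$ is transparent, and hence semisimple. If $z_X\neq 0$, then some map from an indecomposable projective to $X$ is nonzero on the socle, and so is a split injection. Therefore $z$ vanishes on objects with no projective summand, and it vanishes on $\uA$. It follows that $\omega(H_0,\Lambda)=0$. But $\omega(\Lambda,\Lambda)=1$.
\end{proof}

\subsection{Removing a symplectic fermion}

We now work in $\A_{\p}$, and write $\Pi$ for the odd line. Since $\Pi$ is transparent, a morphism $u:\Pi\to H$ can be handled as an odd element, with the usual sign rule. We write $\pm$ for signs which play no role.

Let $\E$ be the exterior algebra on two odd primitives $u$ and $u'$, with the alternating pairing $\omega(u',u)=1$. It is a modular Hopf algebra in $\sVect$. Its form $\vartheta$ is determined by \eqref{eq:ribbon}.

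\begin{lemma}\label{lem:reduce}
Let $H$ be a modular Hopf algebra in $\A_{\p}$, and let $u:\Pi\to H$ be nonzero, central, and primitive. Put $\partial_u=(id\ot\omega(-,u))\Delta$ and $H^u=\ker\partial_u$.
\begin{enumerate}
\item We have $\omega(u,-)=\pm\omega(-,u)$, and $H^u$ is a Hopf subalgebra containing $u$.
\item On any Hopf subalgebra $B$ which contains $u$, multiplication by $u$ has kernel $uB$.
\item $H'=H^u/uH^u$ is a modular Hopf algebra. There is a filtration on $H$, respected by all structure maps, with $\gr H\cong H'\ot\E$ as modular Hopf algebras.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Centrality gives $u^2=0$, and $\vartheta(u)=0$ by parity. The operator $\partial=\partial_u$ is an odd derivation, and it is the transpose of multiplication by $u$. Since $u$ is central, $\partial$ can be computed on either side of the coproduct. So $H^u$ is a Hopf subalgebra. Expand $\vartheta(xu)=\pm\vartheta(ux)$ by \eqref{eq:ribbon}, and cancel $\vartheta$. This gives the stated symmetry. We also find
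\begin{equation}\label{eq:theta}
\vartheta(xu)=\pm\vartheta(\partial x).
\end{equation}
Taking $x=u$ gives $\omega(u,u)=0$, so $u\in H^u$.

(2) The automorphism $x\ot y\mapsto x_{(1)}\ot x_{(2)}y$ of $B\ot B$ carries the differential $u\ot 1$ to $u\ot 1+1\ot u$. So the homology $N$ of $(B,u)$ satisfies $N\ot B\cong N\ot N$. Since $u\neq 0$ we have $\FP N<\FP B$. Hence $N=0$.

(3) By (2) and transposition, $H^u=\partial H$. The subobjects $H^u$ and $uH$ are mutual annihilators, and $H^u\cap uH=uH^u$. In particular $\FP H=4\FP H'$. Put
\[
W_{-2}=0,\quad W_{-1}=uH^u,\quad W_0=H^u+uH,\quad W_1=H.
\]
This filtration is multiplicative and stable under the antipode. The subobjects $W_{-1}$ and $W_0$ are mutual annihilators. So $\omega$ is filtered, its associated graded pairing is nondegenerate, and by transposition the coproduct and counit are filtered. The form $\vartheta$ kills $W_{-1}$, by \eqref{eq:theta}. Hence so does its convolution inverse, which is a polynomial in $\vartheta$. The integral is killed by $u$, so it lies in $uH\subseteq W_0$. Thus $\gr H$ is a modular Hopf algebra. It contains $H'$ as a Hopf subalgebra in degree $0$, and $u$ in degree $-1$.

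The derivation $\partial$ has degree $-1$, and identifies $\gr_1H$ with $\Pi\ot H'$. Let $u'\in\gr_1H$ be the odd element with $\partial u'=1$. It squares to zero for degree reasons. It commutes with $H'$, since the commutators lie in $\gr_1H$ and are killed by $\partial$. We have
\[
\gr_{-1}H=uH',\quad\gr_0H=H'+uu'H',\quad\gr_1H=u'H'.
\]
So multiplication $H'\ot\E\to\gr H$ is a surjective algebra map. It is an isomorphism by dimension.

The form $\omega(-,u')$ is supported in degree $-1$, where it sends $ux$ to $\pm\varepsilon(x)$. On $H'\ot\E$ this is a derivation at the counit, so $u'$ is primitive. Our isomorphism is therefore one of Hopf algebras. Both $u$ and $u'$ are orthogonal to $H'$, by degree. Hence $\omega$ is the product pairing, and $\vartheta$ is the product form by \eqref{eq:ribbon}. The integral is a product of integrals, and the two factors can be normalized separately.
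\end{proof}

\section{Fibers of the derived field theory}
\label{sect:fibers}

We now translate the structure of the coend into a statement about bordisms.

\subsection{Kerler--Lyubashenko functors}

By a theorem of Kerler \cite[Theorem 1]{kerler}, every morphism in $\Cob$ is a word in the braiding and the structure maps of a Hopf algebra on the one-holed torus, together with its ribbon element and integral. A modular Hopf algebra $H$ supplies all of these maps, by means of $\omega$ and its inverse copairing. We write $\KL_H(\Sigma_g)=H^{\ot g}$, and let $\KL_H$ evaluate words in $H$. For $H=C$ this is the functor $\KL_{\A}$ of \cite{kl}. For $H=\E$ it is the symplectic fermion, or Frohman--Nicas, theory \cite{kerler2}.

For a super-modular category $\B$, the relevant Hopf algebra is the \emph{reduced coend} $\bar{C}_{\B}$. This is the quotient of the coend by the radical of its pairing. We write $\KL_{\B}$ for the associated functor. When $\B=\B_0\boxtimes\sVect$ it is the usual theory of the modular category $\B_0$. In general, $\bar{C}_{\B}$-modules form the subcategory of the Drinfeld center generated by the two copies of $\B$. These copies meet in $\sVect$, so the dimension formula of \cite[Section 4]{shimizu} gives $\FP\bar{C}_{\B}=\frac{1}{2}\FP\B$.

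\subsection{The fiber at a vacuum}

\begin{theorem}\label{thm:fiber}
Let $\A$ be modular, and let $\p$ be a vacuum. Then $\A_{\p}$ is super-modular. For some $n\geq 1$, the functor $\DS_{\p}\circ\KL_{\A}$ has a filtration by subfunctors, finite on each surface, with associated graded functor $\KL_{\A_{\p}}\ot\KL_{\E}^{\ot n}$. Furthermore
\[
4^n\cdot\tfrac{1}{2}\FP\A_{\p}=\FP\DS_{\p}(C)\leq\FP\A.
\]
\end{theorem}

\begin{proof}
Consider triples $(H,H_0,V)$ in $\A_{\p}$ of the following kind. Here $H$ is a modular Hopf algebra, $H_0$ is a Hopf subalgebra, and $V\subseteq\Hom(\Pi,H)$ is a space of central primitives which is orthogonal to $H_0$. We require
\[
\FP H\leq 2^{\dim V}\FP H_0.
\]
Applying $\Phi$ to Proposition \ref{prop:exterior} gives such a triple, with $H=\DS_{\p}(C)$ and $V\neq 0$.

Given a triple and $0\neq u\in V$, form $H'$ as in Lemma \ref{lem:reduce}. We have $H_0\subseteq H^u$, and we let $H'_0$ be its image in $H'$. Put
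\[
V'=\{w\in V:\omega(w,u)=0\}/Ku.
\]
This space injects into $\Hom(\Pi,H')$. Indeed, if $w\in uH$ then $uw=0$. Applying $\Delta$ gives $u\ot w=\pm w\ot u$, so that $w\in Ku$.

We claim that $(H',H'_0,V')$ is again a triple. Recall that $\FP H'=\frac{1}{4}\FP H$. There are two cases.
\begin{itemize}
\item Suppose $\omega(w,u)\neq 0$ for some $w\in V$. Then $\dim V'=\dim V-2$. The kernel of $H_0\to H'$ is killed by both $u$ and $\partial_w$. The supercommutator of these operators is a nonzero scalar, so $H'_0\cong H_0$.
\item Otherwise $\dim V'=\dim V-1$. Apply Lemma \ref{lem:reduce}(2) to $B=H_0+uH_0$. It gives $H'_0=B/uB$, and so $\FP H'_0=\frac{1}{2}\FP B\geq\frac{1}{2}\FP H_0$.
\end{itemize}
In both cases the required inequality holds.

After $n\geq 1$ steps we reach $V=0$. The resulting modular Hopf algebra is then a quotient of the original $H_0$, and its pairing is nondegenerate. So it is $\Phi(\bar{H})$, where $\bar{H}$ is the quotient of $H_0\in\R$ by the radical of $\omega$. In particular $\vartheta$ factors through $\bar{H}$.

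By (C2), the coaction of $\bar{H}$ is trivial on transparent objects of $\R$. So, by (C1), these objects have trivial twist. This applies to the algebra $O$. Hence the twist and the coaction both descend to $O$-modules, and $\A_{\p}$ is super-modular. The descended coaction gives a surjective Hopf map from the coend of $\A_{\p}$ to $\Phi(\bar{H})$, which preserves $\omega$ and $\vartheta$. Therefore $\Phi(\bar{H})$ is the reduced coend of $\A_{\p}$.

Since $\DS_{\p}$ is braided monoidal, we have $\DS_{\p}\circ\KL_{\A}=\KL_{\DS_{\p}(C)}$. At each step, Lemma \ref{lem:reduce}(3) shows that every word in the structure maps preserves the product filtrations on the objects $H^{\ot g}$. The associated graded map is the same word, evaluated in $H'\ot\E$. Refining these filtrations successively gives the stated filtration. The dimension formula follows from Theorem \ref{thm:ds} and the equality $\FP C=\FP\A$.
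\end{proof}

\subsection{Derived state spaces}

In \cite{negron} a connected bordism acts on the derived state spaces by applying the theory of \cite{dggpr} to an injective resolution of the label. After identifying $C$ with its dual, this is the action of $\KL_{\A}$ on $\Ext^{\ast}_{\A}(\one,C^{\ot g}\ot X)$.

Fix a label $X$. For each vacuum choose an embedding of $\DS_{\p}(X)$ into an injective object $P_{\p}$, and put
\[
Z^i_{\p}(\Sigma_g)=\Hom_{\A_{\p}}\big(\Pi^{\ot i},\DS_{\p}(C)^{\ot g}\ot P_{\p}\big).
\]

\begin{corollary}\label{cor:states}
For $i>0$, the functors $\DS_{\p}$ induce a map
\[
\Ext^i_{\A}(\one,C^{\ot g}\ot X)\to\prod_{\p}Z^i_{\p}(\Sigma_g)
\]
which commutes with all bordisms in $\Cob$. Its kernel consists exactly of the tensor nilpotent classes. Each $Z^i_{\p}(\Sigma_g)$ is finite-dimensional over the base field of $\A_{\p}$, and has a bordism invariant filtration with associated graded space
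\[
\Hom_{\A_{\p}}\big(\Pi^{\ot i},\ \bar{C}_{\A_{\p}}^{\ot g}\ot(\wedge^{\ast}H_1(\Sigma_g))^{\ot n}\ot P_{\p}\big).
\]
\end{corollary}

\begin{proof}
Positive degree extensions are morphisms in $\uA$, so the kernel is described by Theorem \ref{thm:ds}(1). The functor $\Hom(\Pi^{\ot i},-\ot P_{\p})$ is exact. Apply it to the filtration of Theorem \ref{thm:fiber}.
\end{proof}

\section{Questions}
\label{sect:questions}

Our construction is uniform in $\A$, but it does not compute the categories $\A_{\p}$. The first case to examine is that of quantum groups.

\begin{question}
Let $\A$ be the category of representations of a small quantum group, and let $\p$ lie over a distinguished nilpotent orbit. Does $\A_{\p}$ agree with the category of \cite{ceo,ou} for that orbit, after reducing the M\"uger center and adding symplectic fermions?
\end{question}

In physics the free fields at a vacuum decouple entirely. This suggests a stronger form of Theorem \ref{thm:fiber}.

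\begin{question}
Is $\DS_{\p}(C)$ isomorphic to $\bar{C}_{\A_{\p}}\ot\E^{\ot n}$ as a modular Hopf algebra, before passing to any associated graded object?
\end{question}

\end{document}
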